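\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Fourier's law in isolated interacting many particle systems\\[2mm]
\large A diffusive central limit theorem for a quantum chain\\ with time-independent couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an isolated quantum chain whose subsystems exchange energy through random, time-independent nearest neighbour couplings. In the limit of large subsystem dimension, we prove that the energy profile of every product state obeys the heat equation on the diffusive scale, with a finite and strictly positive diffusion constant. The coupling strength is fixed, the density of excitations is arbitrary, and there is no noise and no external reservoir.
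\end{abstract}

A hot and a cold body in contact exchange energy according to Fourier's law. Together they form an isolated system with a time-independent Hamiltonian. Deriving the law from this dynamics is a long-standing problem \cite{BLR}.

Hartmann, Mahler and Hess \cite{HMH} considered chains of subsystems with nearest neighbour interactions and proved that the total energy of a product state is asymptotically Gaussian; see \cite{CBG} for rates of convergence. One of their aims was to predict the behaviour of such a state at long times. The distribution of the total energy is conserved, however, and does not tell where in the chain the energy goes.

We answer that question for chains of large subsystems with random resonant couplings. The answer is a second central limit theorem, now in space: the energy spreads with a Gaussian profile of width proportional to $\sqrt t$. We know of no earlier derivation of the heat equation for an isolated quantum lattice system with time-independent short range interactions, at fixed coupling and at a finite density of excitations.

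The closest physical model is that of Michel, Mahler and Gemmer \cite{MMG}. They obtained Fourier's law for a single excitation in a chain of randomly coupled subsystems, by a non-rigorous weak coupling argument. Proofs are available for stochastic dynamics \cite{KMP,BO}, for a chain with external chaotic forcing \cite{CLO}, and for a single quantum particle at weak disorder \cite{ESY} or coupled to reservoirs \cite{DK}. Diffusion of a charge has been derived for random circuits \cite{KVH,RPK}, for Floquet circuits of large local dimension \cite{FCDC}, and for a solvable cellular automaton with ballistic carriers \cite{MKP}. Energy diffusion in chains of SYK dots is known at the level of theoretical physics \cite{GQS}.

For local random matrix Hamiltonians, the limit of large dimension was identified in \cite{ML,CC,CGV}. Pollock et al.\ \cite{Pol} computed the energy dynamics when no two terms commute. They treated the extended chain numerically and pointed out that an analytic treatment is missing. Our couplings differ from theirs in being resonant; we return to this below.

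The difficulty is that the same couplings act at all times. The limit of large dimension therefore gives no Markov process, and the energy moves in a quantum environment with memory. We keep this memory exactly. We derive a closed equation for the energy gradient and prove that it has only one stationary solution.

\medskip
\textbf{Notation:}
The chain is a ring $\Z_n$ with $n\ge5$, labelled by the integers in $(-n/2,n/2]$. Subsystem $x$ has the Hilbert space $\C^r\otimes\C^N$ and the Hamiltonian $H_x=h\otimes1$. Here $h$ is any fixed Hermitian $r\times r$ matrix that is not a multiple of the identity.

A GUE matrix of size $M$ is a Hermitian matrix with density proportional to $\exp(-\frac M2\tr W^2)$. The coupling $I_v$ on the bond $v=\{v,v+1\}$ is a direct sum of independent GUE matrices, one on each eigenspace of $H_v+H_{v+1}$. Different bonds are independent. For a fixed $\lambda>0$, we put
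\begin{equation}
H=\sum_x e_x,\qquad e_x=H_x+\lambda I_x,\qquad e_x(t)=e^{itH}e_xe^{-itH}.
\end{equation}
Brackets $\langle\cdot\rangle$ denote the expectation value in the initial state. This may be any state chosen independently of the couplings, in particular any pure or mixed product state. It may depend on $n$ and $N$.

\medskip
\textbf{Theorem:}
There are probability distributions $p^{(n)}_t$ on $\Z_n$ and $p_t$ on $\Z$, and a constant $D$ with $1/40\le D\le1$, all independent of $r$, $h$ and $\lambda$, such that the following holds.

(i) For every $n$, $x$, $t$ and every choice of initial states,
\begin{equation}\label{large}
\langle e_x(t)\rangle-\sum_{x'}p^{(n)}_{\lambda t}(x-x')\langle H_{x'}\rangle\longrightarrow0
\end{equation}
in probability as $N\to\infty$. Moreover $p_t^{(n)}\to p_t$ in $\ell^1$ as $n\to\infty$.

(ii) For all $z_1<z_2$,
\begin{equation}\label{clt}
\lim_{t\to\infty}\ \sum_{z_1\le x/\sqrt{2Dt}\le z_2}p_t(x)=\int_{z_1}^{z_2}\frac{e^{-z^2/2}}{\sqrt{2\pi}}\,dz .
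\end{equation}

(iii) Let the initial state have $\langle H_x\rangle=u_0(x/L)$, with $u_0$ bounded and piecewise continuous. Then, for real $z$ and $t>0$,
\begin{equation}\label{heat}
\lim_{L\to\infty}\lim_{n\to\infty}\lim_{N\to\infty}\langle e_{[Lz]}(L^2t)\rangle=u(z,t),
\end{equation}
where $u$ is the bounded solution of $\partial_tu=\lambda D\,\partial_z^2u$ with $u(\cdot,0)=u_0$.

\medskip
\textbf{Proof:}
Statement (iii) follows from (i) and (ii). We prove these in six steps. The first takes the limit $N\to\infty$. The second derives a closed equation for the energy gradient, and the third bounds its solution. The fourth passes to the infinite chain. The fifth shows that the stationary solution is unique, and the sixth deduces (\ref{clt}). By rescaling time we take $\lambda=1$.

Several ideas are borrowed. Step 1 uses a form of Fell's absorption principle. The passage to gradients is the dual walk of one-dimensional conductance models \cite{Bis}, and the strategy of Step 5 is that of Kozlov \cite{Koz}. Equation (\ref{dyson}) is the Dyson equation of operator-valued semicircular variables \cite{Shl}. The interpolation in Step 3 is related to the bound on the saturated self-energy in \cite{AEK}.

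\medskip
\emph{Step 1: Large subsystems.}
A \emph{heap} is a word in the letters $v\in\Z_n$, where $vw=wv$ if $|v-w|\ge2$. We picture the left end of the word as its top. Let $\cF$ have the orthonormal basis $\delta_y$, indexed by heaps, and let $\Omega$ be the vector of the empty heap. The operators $\ell_v\delta_y=\delta_{vy}$ satisfy $\ell_v^*\Omega=0$ and
\begin{equation}\label{rel}
\ell_v^*\ell_w=\delta_{vw}\quad(|v-w|\le1),\qquad [\ell_v,\ell_w]=[\ell_v^*,\ell_w]=0\quad(|v-w|\ge2).
\end{equation}
Put $s_v=\ell_v+\ell_v^*$ and $V=\sum_vs_v$. We use the following facts from \cite{BS,Kro}. They also hold with several letters on each bond, if only letters on disjoint bonds commute.

The state $\tau=\langle\Omega,\cdot\,\Omega\rangle$ is a faithful trace on the von Neumann algebra $\cM$ generated by the $s_v$. Its moments count the pairings of equal letters in which only pairs on disjoint bonds cross. For each heap $y$ there is a polynomial $\pi_y$ in the $s_v$ with $v\in y$ such that $\pi_y\Omega=\delta_y$. It is a sum of products $\ell_{y'}\ell_{y''}^*$, in which $y'$ and $y''$ together contain exactly the letters of $y$.

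For each spectral projection $P$ of $h\otimes1+1\otimes h$, choose an orthogonal basis of the Hermitian matrices on its range, normalised by $\tr b^2=1/\tr P$. Call all these matrices $b_\alpha$. Then $I_v=\sum_\alpha b_{v,\alpha}\otimes W_{v,\alpha}$, with independent GUE matrices $W_{v,\alpha}$ on $\C^N\otimes\C^N$. Since $\sum_\alpha b_\alpha Ab_\alpha=\sum_PP\tr(PA)/\tr P$,
\begin{equation}\label{avg}
\sum_\alpha b_\alpha^2=1,\qquad \sum_\alpha b_\alpha(h\otimes1)b_\alpha=\sum_\alpha b_\alpha(1\otimes h)b_\alpha=\frac{h\otimes1+1\otimes h}2 .
\end{equation}

The sum $\sum_xH_x$ commutes with every $H_x$ and $I_v$, so it drops out of $e_x(t)$. The Gaussian Poincar\'e inequality shows that $\langle e_x(t)\rangle$ has variance $O(N^{-2})$ at fixed $n$ and $t$. It is thus enough to compute the disorder average of $e_x(t)$. By unitary invariance on each factor $\C^N$, this average equals its normalised partial trace over those factors.

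Expand in $t$ and apply Wick's theorem. A pairing has the weight $\prod_xN^{-2\mathsf g_x}$, where $\mathsf g_x$ is the genus of its restriction to the matrices acting on site $x$. The series converges uniformly in $N$. In the limit, $W_{v,\alpha}$ is therefore replaced by $L_{v,\alpha}+L_{v,\alpha}^*$, where $L_{v,\alpha}$ creates the letter $(v,\alpha)$, and the partial trace is replaced by the vacuum expectation.

By (\ref{avg}), the operators $\tilde\ell_v=\sum_\alpha b_{v,\alpha}\otimes L_{v,\alpha}$ satisfy (\ref{rel}). Hence $\xi\otimes\delta_y\mapsto\tilde\ell_y(\xi\otimes\Omega)$ is an isometry that intertwines $1\otimes s_v$ with $\tilde\ell_v+\tilde\ell_v^*$. The limiting time evolution is thus described by $\psi_t=e^{-itV}\Omega$, and the term $I_x(t)$ contributes $\langle\psi_t,s_x\psi_t\rangle=\tau(s_x)=0$.

The operator $H_x$ does not connect different heaps. Within a heap it is transformed by (\ref{avg}), one letter at a time. Let $\Pi_v$ be the $n\times n$ matrix that replaces the entries $v$ and $v+1$ of a vector by their mean, and let $\Pi_{vy}=\Pi_v\Pi_y$. We obtain (\ref{large}) with
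\begin{equation}\label{pt}
p_t^{(n)}(x-x')=\sum_y|\psi_t(y)|^2\,\Pi_y(x,x') .
\end{equation}

This is a symmetric probability distribution. For traceless $h$, it is also the normalised correlation of $H_x(t)$ and $H_{x'}$ in the tracial state of the limiting model. This has two consequences. First, the Lieb--Robinson bound \cite[Sect.~6.2.1]{BR} gives convergence as $n\to\infty$, with exponential tails uniformly in $n$. This proves (i). Second, the Fourier transform $\hat p_t(k)$ is a real, continuous, positive definite function of $t$.

\medskip
\emph{Step 2: The equation for the gradient.}
We work on the ring until Step 4. If $u(y)=\Pi_yu(\emptyset)$, the gradient $\gamma_v=u_{v+1}-u_v$ changes under the addition of a letter $v$ by
\begin{equation}\label{dual}
\gamma_v\to0,\qquad \gamma_{v\pm1}\to\gamma_{v\pm1}+\tfrac12\gamma_v .
\end{equation}
For $k\in2\pi\Z/n$, let $\gamma^k$ solve (\ref{dual}) with $\gamma^k_v(\emptyset)=e^{ikv}$. Then $|\gamma^k_v|\le\gamma^0_v\le n$. By (\ref{pt}), the mean of $\gamma_0^k$ under $|\psi_t|^2$ is $\hat p^{(n)}_t(k)$.

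The solution $\gamma^0$ is the gradient of a profile $u_x=x+\phi_x$ with periodic $\phi$. A letter $v$ changes $\sum_x\phi_x^2$ by $\gamma_v^0-\frac12(\gamma_v^0)^2$, and this sum starts from zero. Hence, for every heap,
\begin{equation}\label{energy}
\sum_{\rm letters}(\gamma_v^0)^2\le2\sum_{\rm letters}\gamma_v^0 ,
\end{equation}
where for each letter $v$ the gradient is evaluated on the part of the heap below it.

We now introduce an energy variable $\varepsilon$, and put
\[
\cN=L^\infty(\mathbb R)\otimes\cM,\qquad \Tr=\frac1\pi\int d\varepsilon\,\tau,\qquad K=\varepsilon-V .
\]
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\Tr$. For a set $B$ of letters, let $\cM^B$ and $\cN^B$ be the subalgebras in which the $s_v$ with $v\in B$ are omitted. Let $E^B$ be the trace preserving conditional expectation, which deletes the $\pi_y$ containing a letter from $B$. Put $K^B=K+\sum_{v\in B}s_v$. For $B=\{v-1,v,v+1\}$ we write $\cM_v$, $\cN_v$, $E_v$ and $K_v$. Translation by one site is denoted by $\theta$. For $0<\eta\le1$ and $|v-w|=1$, define
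\begin{gather*}
G=(K+i\eta)^{-1},\qquad g^B=E^BG,\qquad g_v=g^{\{v\}},\qquad g_{vw}=g^{\{v,w\}},\\
\Sigma_v=E_vG,\qquad \rho_v=-\im\Sigma_v=\eta E_v(G^*G),\qquad \rho=\rho_0 .
\end{gather*}
Note that $\Tr\rho=1$.

All the identities we need come from marking a letter. Adjoin a second, marked letter on the bond $w$, with creation operator $\ell'$. The form of $\pi_y$ shows that $\ell'^*a\ell'=E_wa$ for $a\in\cM$. Let $\partial\delta_y$ be the sum of the heaps obtained by marking one letter $w$ of $y$. Replacing $\ell_w$ by $\ell_w\cos\vartheta+\ell'\sin\vartheta$ preserves (\ref{rel}), and so preserves the coefficients of $G\Omega$. Differentiation at $\vartheta=0$ gives
\begin{equation}\label{mark}
\partial\,G\Omega=G\ell'G\Omega .
\end{equation}

Call a function on heaps \emph{$w$-adapted} if it does not change when a letter $v$ with $|v-w|\ge2$ is added. As a multiplication operator it then commutes with $\cM_w$. Each $\gamma_w^k$ is $w$-adapted. Two rules apply to vectors $a\ell'\xi$ with $a\in\cM$ and $\xi\in\cF$.

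(a) Multiplication by a $w$-adapted $f$, evaluated below the mark, gives $a\ell'f\xi$. Indeed, this multiplication commutes with all unmarked $\ell_v$ and $\ell_v^*$.

(b) For $v=w\pm1$, deleting the heaps with a letter $v$ above the mark gives $(E^{\{v\}}a)\ell'\xi$. This is checked on $a=\pi_y$.

Since $\ell'^*\partial=\ell_w^*$, equation (\ref{mark}) gives $\ell_w^*G\Omega=\Sigma_wG\Omega$. Project $(K+i\eta)G\Omega=\Omega$ onto the heaps without letters from $B$. For $B=\{v\}$ and $B=\{v,v+1\}$ this yields
\begin{equation}\label{dyson}
(g^B)^{-1}=K^B+i\eta-\sum_{w\in B}\Sigma_w .
\end{equation}
Taking imaginary parts, we find
\begin{equation}\label{ward}
\eta E^{\{v\}}(G^*G)=g_v^*(\rho_v+\eta)g_v=g_v(\rho_v+\eta)g_v^* .
\end{equation}
For $|v-w|\le1$, the map $E_w$ sends each side of (\ref{ward}) to $\rho_w$.

Next, apply (b) to (\ref{mark}), and apply (a) with the indicator that neither $v$ nor $w$ occurs. This shows that the part of $g_v\Omega$ containing $w$, with its lowest $w$ marked, is $g_v\ell'g_{vw}\Omega$. The remaining part is $g_{vw}\Omega$. Marking the lowest $w$ is isometric, and it commutes with left multiplication by $\cM_v$ and right multiplication by $\cM_w$. Hence, for $q\in\cN_v$,
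\begin{equation}\label{split}
Y=E_w(g_v^*qg_v)\quad\text{satisfies}\quad Y=E_w\big(g_{vw}^*(q+Y)g_{vw}\big).
\end{equation}

For a bounded $v$-adapted function $f$, define $m[f]\in\cN_v$ by
\[
\tau(a\,m[f])=\eta\langle G\Omega,af\,G\Omega\rangle\qquad(a\in\cM_v).
\]
This map is positive, and $m[1]=\rho_v$. Let $\E^\eta$ denote the average over $|\psi_t|^2$ and over $t>0$ with weight $2\eta e^{-2\eta t}$. Plancherel's theorem, (\ref{mark}) and (a) give
\begin{equation}\label{flux}
\E^\eta f=\Tr m[f],\qquad \E^\eta\sum_{{\rm letters}\ v}f=\eta^{-1}\Tr(\rho_v\,m[f]).
\end{equation}

Put $m^k=m[\gamma_0^k]$. By (\ref{dual}), $\gamma_0^k$ is the sum of two terms. One is the indicator that the letter $0$ is absent. The other is the sum of $\frac12\gamma^k_w$ over the letters $w=\pm1$ with no letter $0$ above them. Using (\ref{mark}), (a), (b) and translation invariance, we obtain the closed equation
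\begin{gather}
m^k=\mu+\cP_km^k,\qquad \Tr m^k=\int_0^\infty2\eta e^{-2\eta t}\hat p^{(n)}_t(k)\,dt,\label{closed}\\
\mu=\eta E_0(g_0g_0^*),\qquad \cP_km=\frac12\sum_{w=\pm1}e^{ikw}E_0\big(g_0\,\theta^w(m)\,g_0^*\big).\nonumber
\end{gather}
By (\ref{ward}),
\begin{equation}\label{cons}
\Tr\big((\rho+\eta)\mu\big)=\eta,\qquad \Tr\big((\rho+\eta)\cP_km\big)=\cos k\,\Tr(\rho m).
\end{equation}
Therefore
\begin{equation}\label{balance}
\eta\Tr m^k+(1-\cos k)\Tr(\rho m^k)=\eta .
\end{equation}
We shall prove that $\Tr(\rho m^k)-D\Tr m^k\to0$ on the infinite chain as $\eta,k\to0$.

\medskip
\emph{Step 3: Uniform bounds.}
We claim that, uniformly in $n$ and $\eta$,
\begin{equation}\label{bounds}
\|\Sigma_v\|\le1,\qquad\|g_v\|_2\le C,\qquad\|m^0\|_2^2\le2\Tr(\rho m^0)\le2 .
\end{equation}

Write $g=g_0$ and $\Sigma=\Sigma_0$. At fixed $\varepsilon$ the operator $\rho$ is invertible, and (\ref{ward}) gives $E_0(g^*\rho g)\le\rho$ and $E_0(g\rho g^*)\le\rho$. By the Schwarz inequality for $E_0$, both $\rho^{1/2}\Sigma\rho^{-1/2}$ and $\rho^{-1/2}\Sigma\rho^{1/2}$ are contractions. The three lines theorem gives $\|\Sigma\|\le1$, and hence $\rho\le1$.

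For a projection $\chi\in\cM_0$, consider
\[
F(\zeta)=\tau\big(\rho^\zeta\chi\rho^\zeta\,g\,\rho^{-\zeta}\chi\rho^{-\zeta}g^*\big).
\]
The map $a\mapsto\rho^{-1/2}E_0(g\rho^{1/2}a\rho^{1/2}g^*)\rho^{-1/2}$ is completely positive and subunital, hence a contraction. The same holds with $g$ and $g^*$ exchanged. Thus $|F|\le\tau(\chi)$ on the lines $\operatorname{Re}\zeta=\pm\frac12$, and so $F(0)\le\tau(\chi)$.

From now on, $\chi$ is the spectral projection of $K_0$ for $[-R,R]$. We have shown $\|\chi g\chi\|_2^2\le\Tr\chi=2R/\pi$. By (\ref{dyson}),
\begin{equation}\label{tail}
(1-\chi)g=(1-\chi)K_0^{-1}(1+Ag),\qquad A=s_{-1}+s_1+\Sigma-i\eta,\quad\|A\|\le6,
\end{equation}
and there is a corresponding formula for $g(1-\chi)$. Hence
\[
\|g\|_2\le(2R/\pi)^{1/2}+2(2/\pi R)^{1/2}+12\|g\|_2/R .
\]
Since $\|g\|_2\le\|G\|_2<\infty$, the choice $R=24$ proves the second bound.

For the third bound, put $m=m^0$ and $m_2=m[(\gamma_0^0)^2]$. The block matrix $\left(\begin{smallmatrix}m_2&m\\m&\rho\end{smallmatrix}\right)$ is a Gram matrix, so $m_2\ge m\rho^{-1}m$. The operators $\rho^{1/2}m\rho^{-1/2}$ and $\rho^{-1/2}m\rho^{1/2}$ are adjoints of each other, and their scalar product is $\tau(m^2)$. The Cauchy--Schwarz inequality therefore gives
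\[
\tau(m^2)\le\tau(\rho m\rho^{-1}m)\le\tau(\rho m_2).
\]
By (\ref{energy}), (\ref{flux}) and translation invariance, $\Tr(\rho m_2)\le2\Tr(\rho m)$. Finally, $\Tr m^0=1$ by (\ref{balance}). This proves (\ref{bounds}).

Equation (\ref{cons}) and $\rho\le1$ imply, for positive $m\in L^1$,
\[
\eta\Tr\cP_0^{j+1}m\le\Tr(\rho\cP_0^jm)\le(1+\eta)^{-j}\Tr(\rho m).
\]
Consequently
\begin{equation}\label{series}
m^k=\sum_{j\ge0}\cP_k^j\mu ,
\end{equation}
with convergence in $L^1$, uniformly in $n$ and $k$. The series also shows that $\operatorname{Re}(c\,m^k)\le m^0$ for $|c|=1$.

\medskip
\emph{Step 4: The infinite chain.}
Now let $\cF$ and $\cM$ be built from finite heaps on $\Z$. Let $\alpha_t$ be the dynamics generated by $\sum_vs_v$. The algebra $\cN$ is replaced by the crossed product $\cM\rtimes_\alpha\mathbb R$ \cite{Tak}. It is generated by $\cM$ and a self-adjoint operator $K$ with $e^{-itK}ae^{itK}=\alpha_t(a)$. It carries the semifinite trace
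\[
\Tr\int a(t)e^{itK}dt=2\tau(a(0)),\qquad\text{so that}\qquad \Tr\big(af(K)\big)=\frac{\tau(a)}\pi\int f .
\]
We call $a(t)$ the kernel of the element. The same formulas hold on the ring.

For finite $B$, define $K^B$ as before, and let $\cN^B$ be generated by $\cM^B$ and $K^B$. We have $e^{itK}=U_te^{itK^B}$ with quasi-local unitaries $U_t$, and $E^B(ae^{itK^B})=(E^Ba)e^{itK^B}$. The translation $\theta$ fixes $K$. Products of unbounded elements are taken in the algebra of $\Tr$-measurable operators.

At fixed $\eta$, the operators $g^B$, $\Sigma_v$ and $\rho_v$ have kernels bounded by $e^{-\eta|t|}$. The trace of a finite product of them, possibly with conditional expectations inserted, is an absolutely convergent integral of time-evolved quasi-local quantities. By the Lieb--Robinson bound, it converges to its value on $\Z$ as $n\to\infty$.

Define $m^k$ on $\Z$ by (\ref{series}), for all real $k$. Then (\ref{dyson})--(\ref{split}) and (\ref{closed})--(\ref{series}) remain true, with $p_t$ in place of $p_t^{(n)}$. Here operator norm bounds pass to the limit through moments, and the bound on $\|m^0\|_2$ through the partial sums of (\ref{series}). Equation (\ref{split}) passes to the limit first for $q$ with a continuous, compactly supported kernel, and then extends by normality.

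We also need tightness in $K_0$. By (\ref{closed}), $m^0=E_0(g\nu g^*)$ with $\nu=\eta+\frac12(\theta m^0+\theta^{-1}m^0)$. Inserting (\ref{tail}) gives
\begin{equation}\label{tight}
\Tr\big((1-\chi)m^0\big)\le\frac{4\eta}{\pi R}+\frac{74}{R^2}.
\end{equation}

The kernel of $g_v$ depends on $\eta$ only through the factor $e^{-\eta t}$. By (\ref{bounds}), $g_v$ therefore converges in $L^2$ as $\eta\to0$. So do $g_{vw}$, $\Sigma_v$ and $\rho_v$, and the last two stay bounded. Each side of (\ref{ward}) then converges in $L^1$.

From now on these symbols denote the limits, and we display $\eta$ when it is positive. Thus
\begin{equation}\label{ward0}
\rho_w=E_w(g_v^*\rho_vg_v)\quad(|v-w|\le1),\qquad \Tr\rho=1 .
\end{equation}
We have $\im g_{vw}\le0$. Moreover $g_{vw}$ is injective, because (\ref{dyson}) gives $g_{vw}=(K^{\{v,w\}}+i)^{-1}(1+A'g_{vw})$ with a bounded $A'$.

\medskip
\emph{Step 5: Uniqueness of the stationary solution.}
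For $a\in\cN_0$ we write $a_v=\theta^v(a)$. We begin with an irreducibility property.

\medskip
\emph{Claim. If $p\in\cN_0$ is a projection and $(1-p_v)g_vp_w=0$ whenever $|v-w|=1$, then $p=0$ or $p=1$.}

\medskip
Fix such $v$ and $w$. Let $Y=E_w(g_v^*(1-p_v)g_v)$, and let $\hat p\ge p_w$ be the projection onto the kernel of $Y$. Multiply (\ref{split}), with $q=1-p_v$, by $\hat p$ and take the trace. Since $Y(\eta)\to Y$ in $L^1$, the left side tends to zero. Since $Y(\eta)^{1/2}\to Y^{1/2}$ and $g_{vw}(\eta)\to g_{vw}$ in $L^2$, we obtain
\[
(1-p_v)g_{vw}\hat p=0,\qquad (1-\hat p)g_{vw}\hat p=0 .
\]

Thus $T=g_{vw}\hat p=\hat pg_{vw}\hat p$ is injective on the range of $\hat p$, and $\im T\le0$. If $e$ is a projection with $T^*e=0$, then $e(\im T)e=0$. This forces $(\im T)e=0$, and hence $Te=0$. So the range of $T$ is dense in the range of $\hat p$. It follows that $p_w\le\hat p\le p_v$. Exchanging $v$ and $w$ shows that $p$ is translation invariant.

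For $a\in\cM$, the translates $\theta^v(a)$ tend weakly to $\tau(a)$ as $v\to\infty$. Hence $\Tr(paf(K))=\tau(a)\Tr(pf(K))$ for bounded integrable $f$. This implies $p=\phi(K)$ for an indicator function $\phi$.

Consider $E_0$ followed by the conditional expectation onto the functions of $K$. This map fixes $p$, and it multiplies $e^{itK}$ by $c(t)=\tau(|E_0U_t|^2)$, where $U_t$ is taken for $B=\{-1,0,1\}$. It is therefore a convolution with a probability measure. The function $c$ is integrable because $\Sigma_0\in L^2$, so this measure has a density. Thus $\phi$ agrees almost everywhere with a continuous function, and must be constant. The claim is proved.

By (\ref{ward0}), the claim applies to the projection onto the kernel of $\rho$. Since $\rho\ne0$, we conclude that $\rho$ is injective. Define
\[
\cP^*b=\frac12\sum_{v=\pm1}E_0(g_v^*b_vg_v),\qquad b\in\cN_0 .
\]
This is the adjoint of $\cP_0$ at $\eta=0$, and $\cP^*\rho=\rho$. The formula
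\[
\cP^*(\rho^{1/2}X\rho^{1/2})=\rho^{1/2}\Theta(X)\rho^{1/2}
\]
therefore defines a normal, unital, completely positive map $\Theta$ on $\cN_0$. Call a positive $m\in L^1(\cN_0)$ \emph{stationary} if the functional $\varphi_m(X)=\Tr(m\rho^{1/2}X\rho^{1/2})$ is $\Theta$-invariant. We show that any two stationary elements are proportional.

Let $m\ne0$ be stationary, and put $Z=\frac12\sum_{w=\pm1}g_0m_wg_0^*$. Let $e$ be the spectral projection of $\rho$ for $(\delta,\infty)$. Stationarity gives $\Tr(b^{1/2}Zb^{1/2})=\Tr(bm)$ for positive $b\in e\cN_0e$. As $\delta\to0$, $e$ increases to $1$. Hence $Z\in L^1$ and $m=E_0Z$. The support of $m$ therefore satisfies the hypothesis of the claim, and equals $1$. Thus $\varphi_m$ is faithful.

Now let $X=X^*$ satisfy $\Theta(X)=X$. Then $\Theta(X^2)\ge X^2$, and equality holds because $\varphi_m$ is faithful and invariant. Choose $a^j\in\cN_0$, with continuous compactly supported kernels, such that $\rho^{1/2}a^j\to X\rho^{1/2}$ in $L^2$. Expanding the squares and using $\Theta(X)=X$ and $\Theta(X^2)=X^2$, we find
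\[
\frac12\sum_{v=\pm1}\big\|X_v\rho_v^{1/2}g_v-\rho_v^{1/2}g_va^j\big\|_2^2=\big\|X\rho^{1/2}-\rho^{1/2}a^j\big\|_2^2\longrightarrow0 .
\]
After translation, both $\rho^{1/2}g_0a^j_1$ and $\rho^{1/2}g_0a^j_{-1}$ converge to $X\rho^{1/2}g_0$. Hence
\begin{equation}\label{two}
\big\|\rho^{1/2}g_0(a^j_1-a^j_{-1})\big\|_2\longrightarrow0 .
\end{equation}

For $a^*=c+\int b(t)e^{itK}dt$, with $c$ a scalar and $b$ continuous and compactly supported, put
\[
\Gamma(a)=c\,\Omega+\int b(t)\Omega\,dt\in\cF .
\]
The trace formula gives $\eta\Tr(a^*G^*Ga)\to\|\Gamma(a)\|^2$ as $\eta\to0$. Together with (\ref{ward}), this yields
\[
\|\Gamma(a)\|=\|\rho^{1/2}g_0a\|_2\quad(a\in\cN^{\{0\}}),\qquad \|\Gamma(a)\|=\|\rho^{1/2}a\|_2\quad(a\in\cN_0).
\]
By the second identity, $\Gamma(a^j)$ converges in $\cF$. Both $\cN_1$ and $\cN_{-1}$ lie in $\cN^{\{0\}}$. By the first identity and (\ref{two}), the limit is therefore invariant under translation by two sites.

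The only such vectors in $\cF$ are the multiples of $\Omega$. Hence $\rho^{1/2}a^j\to c\rho^{1/2}$ for a scalar $c$, and $X=c$. So all fixed points of $\Theta$ are scalars.

For any $X\in\cN_0$, a weak cluster point of the Ces\`aro means of $\Theta^j(X)$ is a fixed point, hence a scalar. This scalar equals $\varphi_m(X)/\varphi_m(1)$ for every stationary $m\ne0$. All the $\varphi_m$ are thus proportional. Since $\rho$ is injective, so are all stationary $m$.

\medskip
\emph{Step 6: The diffusive limit.}
Let $\eta\to0$ and $k\to0$ along any sequence. Put $\tilde m=m^0+\operatorname{Re}(c\,m^k)$ with $c\in\{0,1,i\}$. Then $0\le\tilde m\le2m^0$. By (\ref{bounds}), a subsequence converges weakly in $L^2$ to some $\bar m\ge0$. By (\ref{tight}) and the $L^2$ convergence of $\rho(\eta)$,
\[
\Tr\tilde m\to\Tr\bar m,\qquad \Tr(\rho(\eta)\tilde m)\to\Tr(\rho\bar m).
\]

Equation (\ref{closed}) and $\|\mu\|_1\le C^2\eta$ give $\|\tilde m-\cP_0\tilde m\|_1=O(\eta+|k|)$. Test this with $b(\eta)=\rho(\eta)^{1/2}X\rho(\eta)^{1/2}$, where $0\le X\le1$. Both $b(\eta)$ and its image under the adjoint of $\cP_0$ lie between $0$ and $\rho(\eta)\le1$. They converge in $L^1$, and hence in $L^2$. It follows that $\bar m$ is stationary.

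The case $c=0$ provides a stationary element $m^+$ of trace one, which is unique by Step 5. Define
\begin{equation}\label{D}
D=\Tr(\rho\,m^+).
\end{equation}
Every limit $\bar m$ is a multiple of $m^+$. Therefore
\begin{equation}\label{const}
\Tr(\rho(\eta)m^k)-D\Tr m^k\longrightarrow0\qquad(\eta,k\to0).
\end{equation}

We have $D\le1$ because $\rho\le1$. By (\ref{bounds}), $\|m^+\|_2^2\le2D$. Equation (\ref{tight}) with $R=20$ then gives
\[
0.815\le\Tr(\chi m^+)\le(40/\pi)^{1/2}(2D)^{1/2},
\]
and so $D\ge1/40$.

Finally, take $k=\xi/L$ and $2\eta=\beta/L^2$. By (\ref{closed}), (\ref{balance}) and (\ref{const}),
\[
\lim_{L\to\infty}\int_0^\infty\beta e^{-\beta t}\,\hat p_{L^2t}(\xi/L)\,dt=\frac\beta{\beta+D\xi^2}\qquad(\beta>0).
\]
By Step 1, $t\mapsto\hat p_{L^2t}(\xi/L)$ is the characteristic function of a symmetric probability measure $\nu_L$. The integral above equals $\int\beta^2(\beta^2+\omega^2)^{-1}d\nu_L(\omega)$. Convergence of these Stieltjes transforms shows that $\nu_L$ tends weakly to the Cauchy distribution of width $D\xi^2$. Hence $\hat p_{L^2t}(\xi/L)\to e^{-D\xi^2|t|}$. L\'evy's continuity theorem gives (\ref{clt}), and the proof is complete.

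\medskip
\textbf{Discussion and Generalisations:}
The limit $N\to\infty$ does not turn the subsystems into heat baths. Each of them has bounded energy and finite heat capacity, whatever $N$ is. Nor is there a weak coupling limit, since time tends to infinity at fixed $\lambda$. The memory of the dynamics is contained in $g_v$ and enters the value (\ref{D}).

By a diagonal argument, (\ref{heat}) also holds along sequences of finite systems, with $n$ and $N$ growing sufficiently fast with $L$. Our proof gives no rate for this growth. It does not cover fixed $N$.

The resonance condition is used in Step 1. It makes $\sum_xH_x$ and $\sum_vI_v$ separately conserved. For states prepared independently of the couplings, the density of the second quantity stays at zero, and so (\ref{heat}) describes the full energy density. We do not treat states prepared with a nonzero profile of $I_v$. The transport of that part of the energy, which is the subject of \cite{Pol}, remains open.

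The theorem concerns quantum expectation values for typical couplings. We have not determined the fluctuations of a measured profile. Formula (\ref{pt}) holds on any lattice, but the positive evolution (\ref{dual}) is special to one dimension.

\medskip
\textbf{Examples:}
First, take two levels, $h=\operatorname{diag}(0,\Delta)$. This gives a many-excitation relative of the model of \cite{MMG}. Start from a product of Gibbs states with temperatures $T_0(x/L)$. By unitary invariance, the disorder averaged state of each subsystem remains a function of $H_x$. With two levels it is thus a Gibbs state, whose temperature is fixed by $u=\Delta/(1+e^{\Delta/T})$. Equation (\ref{heat}) becomes
\[
c(T)\,\partial_tT=\partial_z\big(\kappa(T)\,\partial_zT\big),\qquad\kappa(T)=\lambda D\,c(T),
\]
where $c=du/dT$ is the heat capacity of a subsystem. This is Fourier's law, valid for arbitrary temperature differences.

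Second, take a truncated oscillator, $h=\operatorname{diag}(0,1,\dots,r-1)$. The map (\ref{avg}) then redistributes the quanta uniformly over the allowed configurations of two neighbours. The chain is a Hamiltonian counterpart of the stochastic model of \cite{KMP}. Its diffusion constant is again $\lambda D$.

\medskip
\textbf{Applications:}
We give two consequences for the infinite chain, with the limits $N\to\infty$ and $n\to\infty$ understood.

\textbf{a:} Join two half-chains with energy densities $u_-$ and $u_+$. By (\ref{large}), the right half gains the energy $Q(t)=(u_--u_+)\sum_{x>0}x\,p_{\lambda t}(x)$.

The inequality $1-\cos a\le3a^2/(1+a^2)$, positive definiteness in $t$, and (\ref{balance}) with $2\eta=1/t$ give $1-\hat p_t(k)\le3k^2t$ for $t\ge\frac12$. Hence $\sum_xx^2p_t(x)\le6t$. First moments therefore converge in (\ref{clt}), and
\[
Q(t)\sim(u_--u_+)\sqrt{\lambda Dt/\pi}\qquad(t\to\infty).
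\]

\textbf{b:} The product of Gibbs states at a common temperature is stationary. In this state, (\ref{large}) shows that the covariance of $e_x(t)$ and $H_0$ equals $\operatorname{Var}(H_0)\,p_{\lambda t}(x)$. Letting $k\to0$ in (\ref{balance}), and then using (\ref{const}), we obtain
\[
\lim_{\beta\to0}\ \frac{\beta^2}2\int_0^\infty e^{-\beta t}\sum_xx^2p_{\lambda t}(x)\,dt=\lambda D .
\]
The diffusion constant defined by equilibrium correlations thus exists. It agrees with the one that governs the relaxation (\ref{heat}) far from equilibrium.

\medskip
In summary, we have derived the heat equation from the Schr\"odinger equation for an isolated chain of large subsystems with random resonant couplings. It holds for every product state with a macroscopic energy profile, and its diffusion constant is finite and positive. The proof rests on the exact equation (\ref{closed}) for the energy gradient and on the uniqueness of its stationary solution.

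\end{document}
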